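\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=\upshape(\arabic*)}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[equation]{Setup}
\newtheorem{notation}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\FA}{\mathrm{FA}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\lf}{\mathrm{lf}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
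\newcommand{\fa}{\mathfrak{a}}
\newcommand{\bs}{\backslash}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\colim}{colim}

\begin{document}

\title{Fixed points of higher rank lattices via Thom classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a lattice in a simple Lie group $G$ of real rank $r\geq 2$.
By a classical theorem, $\Gamma$ fixes a point whenever it acts on a tree.
Farb conjectured that the same holds for $\mathrm{CAT}(0)$ complexes of
dimension less than $r$. We prove this conjecture, and more generally we find a
finite orbit on every acyclic complex of dimension less than $r$.
The obstructions to a finite orbit are Thom classes of the kind from which
Nitsche, Schick and Zeidler build transfer maps in group homology.
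We show that all such classes vanish below the rank, with arbitrary
coefficients. The same construction shows that a locally symmetric manifold
$\pi\bs X$ of $G$ with infinite volume and positive injectivity radius satisfies
$\cd\pi\leq\dim X-r$. This bound is attained for $\SL_n(\R)$.
\end{abstract}

\section{Introduction}

We begin with a well-known consequence of Kazhdan's property~(T), see
Watatani~\cite{Watatani}.

\begin{theorem}\label{thm:tree}
Every action on a tree of a lattice in a simple Lie group of real rank at least
two has a fixed point.
\end{theorem}

Following Farb~\cite{Farb}, a group has \emph{property $\FA_n$} if each of its
actions by cellular isometries on a complete $\mathrm{CAT}(0)$ complex of
dimension at most $n$ has a fixed point. Farb used Helly's theorem and nilpotent
subgroups to prove $\FA_{q-1}$ for a large class of arithmetic groups of
$\Q$-rank $q\geq2$. The assertion that every lattice in a simple Lie group of
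\emph{real} rank $r$ has $\FA_{r-1}$ is known as Farb's conjecture; see also the
survey of Bader and Sauer~\cite{BaderSauerSurvey}. Theorem~\ref{thm:tree} is the
case $r=2$.

The Helly argument does not apply to cocompact lattices, which have no unipotent
elements. For these, the strongest result known to us in large rank is due to
Fr\k{a}czyk and Lowe~\cite{FraczykLowe}. Using minimal submanifolds, they proved
$\FA_{\lfloor n/8\rfloor-1}$ for cocompact lattices in $\SL_n(\R)$. The
conjecture predicts $\FA_{n-2}$.

\medskip

Throughout, $G$ is a connected semisimple Lie group with finite centre and
without compact factors, $r\geq2$ is its real rank, and $X$ is its symmetric
space. \emph{We assume that every simple factor of $G$ has property~(T).}
This is automatic if $G$ is simple. In general it excludes only the factors
locally isomorphic to $\mathrm{SO}(n,1)$ or $\mathrm{SU}(n,1)$.

Our first result proves the conjecture. No curvature assumption is needed.

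\begin{theorem}[see Section~\ref{sec:fixed}]\label{thm:fixed}
Let $\Gamma<G$ be an irreducible lattice, cocompact or not, and let $R\neq0$ be
a commutative ring. Suppose that $\Gamma$ acts by cellular automorphisms on an
$R$-acyclic CW-complex $Y$ with $\dim Y<r$. Then some vertex of $Y$ has a finite
orbit. In particular, $\Gamma$ has property $\FA_{r-1}$.
\end{theorem}

The approach comes from the work of Nitsche, Schick and Zeidler~\cite{NSZ} on
submanifold obstructions to positive scalar curvature, which builds on ideas of
Engel~\cite{Engel}. For a subgroup $\pi<\Gamma$ they consider the groups
\begin{equation}\label{eq:NSZ}
  \colim_{Q}\HH^k_\pi(\mathrm{E}\Gamma,\mathrm{E}\Gamma\setminus Q),
\end{equation}
where $Q$ runs over the \emph{$\Gamma$-locally $\pi$-precompact} sets. These are
the $\pi$-invariant sets which meet each $\Gamma$-orbit of cells in only finitely
many $\pi$-orbits. Every element of \eqref{eq:NSZ} defines a transfer
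$\HH_*(\Gamma)\to\HH_{*-k}(\pi)$. Their key idea is that the Thom class of a
codimension $k$ submanifold should be regarded as such an element. They achieve
this by an extension over the cells of $\mathrm{E}\Gamma$ during which the
support is kept under control.

An action on a contractible $k$-complex $Y$ produces classes of this kind.
Suppose for simplicity that $\Gamma$ is torsion-free and cocompact, and take an
equivariant map $X\to Y$ in general position. The preimage of the centre of a
$k$-cell with stabilizer $\pi$ covers a closed submanifold of codimension $k$ in
$\pi\bs X$. If the Thom classes of these submanifolds vanish in \eqref{eq:NSZ},
then on the chain level the map can be pushed off the $k$-cells, and the argument
can be repeated in dimension $k-1$. In our situation \eqref{eq:NSZ} is the group
$\HH^k(\Gamma;\Z[\Gamma/\pi])$. So Theorem~\ref{thm:fixed} is reduced to the
following statement.

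\begin{theorem}[see Section~\ref{sec:vanishing}]\label{thm:vanishing}
Let $\Gamma<G$ be an irreducible lattice, let $\pi<\Gamma$ have infinite index,
and let $V$ be any $\Z\pi$-module. Then
\[
  \HH^k(\Gamma;\Z\Gamma\otimes_{\Z\pi}V)=0\qquad\text{for all }k<r.
\]
\end{theorem}

Bader and Sauer~\cite{BaderSauer} proved vanishing in the same range for unitary
representations without invariant vectors, such as $\ell^2(\Gamma/\pi)$. That
does not suffice for the argument above, which ends with an invariant $0$-chain
of total mass one. The total mass is not defined on $\ell^2$-chains.

Theorem~\ref{thm:vanishing} also restricts open covers of locally symmetric
manifolds.

\begin{corollary}[see Section~\ref{sec:fixed}]\label{cor:cover}
Let $\Gamma<G$ be a torsion-free irreducible lattice. If $\Gamma\bs X$ is covered
by connected open sets, no $r+1$ of which have a common point, then the
fundamental group of one of these sets has an image of finite index in $\Gamma$.
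\end{corollary}

Our last result concerns discrete subgroups which need not lie in a lattice.
Connell, McReynolds and Wang~\cite{CMW} showed, for subgroups of infinite covolume
and under a lower bound on the injectivity radius, that the homological dimension
falls short of $\dim X$ by a fixed fraction of the rank. We obtain the full rank.

\begin{theorem}[see Section~\ref{sec:dimension}]\label{thm:dimension}
Let $G$ be simple and let $\pi<G$ be discrete and torsion-free. If $\pi\bs X$ has
infinite volume and positive injectivity radius, then
\[
  \cd\pi\leq\dim X-r .
\]
In particular, this holds for every subgroup of infinite index in a torsion-free
cocompact lattice.
\end{theorem}

Equality occurs in $\SL_n(\R)$ for every $n\geq3$, and the condition on the
injectivity radius cannot be omitted; see Examples~\ref{ex:sharp}
and~\ref{ex:cusp}.

\medskip

All of these results follow from one geometric statement,
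Theorem~\ref{thm:push}: the $(r-1)$-skeleton of $\pi\bs X$ can be pushed properly
to infinity. Section~\ref{sec:setup} fixes the setup. In
Section~\ref{sec:sectors} we show that a random Weyl sector with a distant tip is
unlikely to meet a given compact subset of $\pi\bs X$. In
Section~\ref{sec:construction} we map the skeleton to the Tits building, one cell
at a time, using random apartments. The Lov\'asz local lemma allows us to control
the supports for all cells at once. Section~\ref{sec:applications} contains the
applications.

Several ingredients have been used before. Leuzinger and
Young~\cite{LeuzingerYoung} filled cycles below the rank by means of random flats
and generic opposite chambers, and our carriers are modelled on their idea. Like
them, we rely on the fact that generic flats make only shallow excursions into the
cusps, which goes back to Kleinbock and Margulis~\cite{KleinbockMargulis}. The
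connectivity of buildings is the source of the bound $r$ in the vanishing theorems
of Monod~\cite{Monod} and of~\cite{BaderSauer}. Uniform decay of matrix
coefficients is applied to subgroups of infinite covolume in~\cite{FraczykLowe}.
A related reduction of fixed point properties to vanishing, with
$L^1$-coefficients, is discussed in~\cite{BaderSauerSurvey}.

Two questions remain outside the scope of the method. We do not treat irreducible
lattices in products having a factor without property~(T), because we lack the
decay estimate of Lemma~\ref{lem:decay} for them. Nor do we treat actions on
$\mathrm{CAT}(0)$ spaces which preserve no cell structure.

\section{Geometric setup}\label{sec:setup}

This section collects the spaces and the notation used in the proofs.

\begin{setup}\label{setup}
Assume that $G=G_1\times\dots\times G_l$ has trivial centre, with simple factors
$G_i$. Fix $o\in X$ with stabilizer $K$. Let $\pi<G$ be a discrete torsion-free
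subgroup of infinite covolume, of one of the following two kinds.
\begin{itemize}
\item[(L)] The group $\pi$ has infinite index in a torsion-free irreducible
lattice $\Gamma$. If $\Gamma$ is cocompact, put $Z=X$. Otherwise we require
$\Gamma$ to be an arithmetic subgroup of a $\Q$-group $\mathbf G$ with
$\mathbf G(\R)^\circ=G$, and $Z\supset X$ is the Borel--Serre bordification.
The \emph{depth} of $y\in X$ is $\dep(y)=d(y,\Gamma o)$.
\item[(U)] The group $G$ is simple and $\pi\bs X$ has positive injectivity
radius. Put $Z=X$ and $\dep=0$.
\end{itemize}
For every integer $m\geq-1$ let
\[
  T_m=\{y\in X\mid d(y,\pi o)\leq m\,(\dep(y)+1)\}.
\]
These sets are closed and $\pi$-invariant. They increase from $T_{-1}=\emptyset$
and exhaust $X$. We call a $\pi$-equivariant map \emph{$\pi$-proper} if it
induces a proper map of the quotients by $\pi$.
\end{setup}

For non-cocompact $\Gamma$ we need the following facts from reduction theory.
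The space $Z$ is a contractible manifold with corners whose interior is $X$, and
$\Gamma$ acts on it freely, properly and cocompactly. There is a finite union
$\mathfrak S$ of Siegel sets whose closure $\overline{\mathfrak S}$ in $Z$ is
compact and satisfies $\Gamma\overline{\mathfrak S}=Z$; see
\cite[\S9]{BorelSerre}. Moreover, there is a constant $c$ with
\begin{equation}\label{eq:siegel}
  d(y,o)\leq c\,(d(y,\Gamma o)+1)\qquad\text{for all }y\in\mathfrak S.
\end{equation}
This is a weak form of the main theorem of~\cite{Leuzinger}.

\begin{lemma}\label{lem:model}
In Setup~\ref{setup} there are a simplicial complex $E$ on whose simplices $\pi$
acts freely, $\pi$-proper maps $u\colon E\to X$ and $\psi\colon Z\to E$, and a
constant $D$ with the following properties.
\begin{enumerate}
\item\label{it:bounded} Every vertex of $E$ has at most $D$ neighbours, and the
image of every simplex under $u$ has diameter at most $D$.
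\item\label{it:dominate} The map $u\circ\psi\colon Z\to Z$ is homotopic to the
identity by a $\pi$-proper homotopy.
\item\label{it:mult} For $x\in u(E)$, the projection $B(x,1)\to\pi\bs X$ is at
most $D$-to-one. In case \textup{(L)} so is the projection to $\Gamma\bs X$.
\item\label{it:compact} For every compact set $C\subset\pi\bs Z$ there is an $m$
such that $T_m$ contains the closed $D$-neighbourhood of the set of points of $X$
lying over $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (L), lift a triangulation of the compact space $\Gamma\bs Z$. Let $E=Z$
and $\psi=\mathrm{id}$. The action is free and both $X$ and $Z$ are contractible.
Hence there is a $\Gamma$-map $u\colon Z\to X$, and it is $\Gamma$-homotopic in
$Z$ to the identity. Cocompactness gives the properness assertions as well as
\ref{it:bounded} and~\ref{it:mult}.

Property \ref{it:compact} is clear if $\Gamma$ is cocompact. Otherwise, $C$ is
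covered by the images of finitely many $\Gamma$-translates of
$\overline{\mathfrak S}$. By \eqref{eq:siegel}, the points of $X$ over $C$
therefore lie in some $T_m$. Since the depth is $1$-Lipschitz, their
$D$-neighbourhood lies in $T_{m'}$ for a larger $m'$.

In case (U), choose $\varepsilon>0$ smaller than the injectivity radius. Let
$S\subset X$ be the preimage of a maximal $\varepsilon$-separated subset of
$\pi\bs X$. The simplices of $E$ are the subsets of $S$ of diameter less than
$2\varepsilon$. Define $u$ by centres of mass, and define $\psi$ by an invariant
partition of unity subordinate to the open $\varepsilon$-balls around $S$. Balls
are convex, so $d(u\psi(x),x)\leq\varepsilon$, and the geodesic homotopy gives
\ref{it:dominate}. Comparing volumes of balls gives \ref{it:bounded} and
\ref{it:mult}. Finally, $T_m$ is the closed $m$-neighbourhood of $\pi o$, which
gives~\ref{it:compact}.
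\end{proof}

\begin{notation}\label{not:sectors}
The boundary $\partial X$ is a spherical building of dimension $r-1$. Its set of
chambers is the compact manifold $\cF=G/P$, where $P$ is a minimal parabolic
subgroup. Let $\fa^+$ be the corresponding closed Weyl chamber. For $x=go$ and
$\xi=gkP$ with $k\in K$, the \emph{sector} from $x$ to $\xi$ is the isometric
embedding
\[
  s_{x,\xi}\colon\fa^+\to X,\qquad s_{x,\xi}(a)=gk\exp(a)\,o .
\]
Its image is the union of the rays from $x$ to the points of the closed chamber
$\xi$. Let $\nu_x$ be the unique probability measure on $\cF$ which is invariant
under the stabilizer of $x$. For a constant $\kappa$ depending only on $G$,
\begin{equation}\label{eq:compare}
  d\bigl(s_{x,\xi}(a),s_{x',\xi}(a)\bigr)\leq d(x,x')
  \qquad\text{and}\qquad
  \nu_x\leq e^{\kappa d(x,x')}\nu_{x'} .
\end{equation}
The first inequality is the convexity of the distance between asymptotic rays.
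The second is the usual bound on the Poisson kernel.
\end{notation}

\section{Escape of random sectors}\label{sec:sectors}

In this section we assume Setup~\ref{setup} and show that most sectors avoid the
sets $T_m$. The analytic input is the uniform decay of matrix coefficients.

\begin{theorem}[\cite{Cowling,CHH}; see also \cite{Oh}]\label{thm:cowling}
Let $H$ be a connected non-compact simple Lie group with finite centre and
property~\textup{(T)}. Let $o$ be a point of its symmetric space, with stabilizer
$L$. There are $c,\delta>0$ such that
\[
  |\langle\rho(h)v,w\rangle|\leq c\,e^{-\delta d(o,ho)}\|v\|\,\|w\|
\]
for every unitary representation $\rho$ of $H$ without non-zero invariant
vectors, all $L$-invariant vectors $v,w$ and all $h\in H$.
\end{theorem}

For $a\in\fa^+$ consider the averaging operator
\[
  (M_af)(x)=\int_{\cF}f\bigl(s_{x,\xi}(a)\bigr)\,d\nu_x(\xi).
\]
It commutes with $G$. On $L^2(\pi\bs X)=L^2(\pi\bs G)^K$ it is the compression of
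right translation by $\exp a$ to the $K$-invariant vectors, so it has norm at
most one. The same holds with $\Gamma$ in place of $\pi$.

\begin{lemma}\label{lem:decay}
There are $c_0,\delta>0$ such that $\|M_a\|\leq c_0e^{-\delta|a|}$ on
$L^2(\pi\bs X)$ for all $a\in\fa^+$. In case \textup{(L)}, the same bound holds
on the orthogonal complement of the constants in $L^2(\Gamma\bs X)$.
\end{lemma}

\begin{proof}
The operator $M_a$ is a product of the corresponding operators for the factors
$G_i$. By Theorem~\ref{thm:cowling}, it suffices to show that no $G_i$ fixes a
non-zero vector in the representations in question. If $G$ is simple this is
clear, because $\pi\bs G$ has infinite volume.

So assume case (L) with $l\geq2$. Write $G=G_i\times G'$, and denote the
projection to $G'$ by a prime. By irreducibility, $\Gamma'$ is dense in $G'$.
Hence $G_i$ acts ergodically on $\Gamma\bs G$, which proves the second assertion.

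Suppose that $G_i$ fixes a non-zero vector in $L^2(\pi\bs G)$. Then there is a
$G_i$-invariant set $A\subset\pi\bs G$ of finite positive measure. Up to a null
set, its preimage in $G$ is $G_i\times A'$ for a $\pi'$-invariant set $A'$. The
function
\[
  \Gamma g\longmapsto\sum_{\pi\gamma\in\pi\bs\Gamma}\one_{A'}(\gamma'g')
\]
is integrable and $G_i$-invariant, so it equals a constant $b<\infty$ almost
everywhere. Choose $A''\subset A'$ of finite positive Haar measure. Choose an open
neighbourhood $U$ of the identity in $G'$ such that $h^{-1}A'$ contains at least
half of $A''$ for every $h\in U$. Integrating the sum over $g'\in A''$, we see that
at most $2b$ cosets $\pi\gamma$ contain an element which projects into $U$.

Since $\Gamma'$ is dense, finitely many cosets of the closure of $\pi'$ cover $U$.
This closure is therefore open, and so it is all of $G'$. Then $A'$ is conull,
and $A$ has infinite measure. This is a contradiction.
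\end{proof}

To pass from $L^2$-bounds to bounds at a point, we move the tip of the sector.
Let $W\subset X$ be a Borel set and let $W^+$ be its closed $1$-neighbourhood. If
$s_{x,\xi}(a)\in W$ and $x'\in B(x,1)$, then $s_{x',\xi}(a)\in W^+$ by
\eqref{eq:compare}. We average over $x'$ and use the second part of
\eqref{eq:compare}. This gives a constant $c_1$, depending only on $X$, with
\begin{equation}\label{eq:local}
  \nu_x\{\xi\mid s_{x,\xi}(a)\in W\}\leq c_1\int_{B(x,1)}M_a\one_{W^+}\,d\vol .
\end{equation}

\begin{lemma}\label{lem:cusp}
There is a constant $c_2$ such that, for all $x\in u(E)$, $a\in\fa^+$ and
$t\geq0$,
\[
  \nu_x\{\xi\mid \dep(s_{x,\xi}(a))>t\}\leq c_2e^{-\delta t}.
\]
\end{lemma}

\begin{proof}
In case (U) the set is empty. In case (L), consider the subsets $A=\{\dep<1\}$
and $B_t=\{\dep\geq t\}$ of $\Gamma\bs X$. If $t\geq1$ and $|a'|=t-1$, then
$\langle M_{a'}\one_{B_t},\one_A\rangle=0$. Lemma~\ref{lem:decay} therefore gives
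\[
  \frac{\vol(A)\vol(B_t)}{\vol(\Gamma\bs X)}
  \leq c_0e^{-\delta(t-1)}\vol(A)^{1/2}\vol(B_t)^{1/2}.
\]
Thus $\|\one_{B_t}\|_2$ is at most a constant times $e^{-\delta t}$. Now apply
\eqref{eq:local} to $W=\{\dep>t\}$, whose $1$-neighbourhood lies over $B_{t-1}$.
By Lemma~\ref{lem:model}\ref{it:mult} and the Cauchy--Schwarz inequality, the
right-hand side is at most a constant times
$\|M_a\one_{B_{t-1}}\|_2\leq\|\one_{B_{t-1}}\|_2$. This proves the claim for
$t\geq2$, and enlarging $c_2$ takes care of $t<2$.
\end{proof}

Let $q_m(x)$ be the $\nu_x$-measure of the set of chambers $\xi$ for which the
sector $s_{x,\xi}$ meets $T_m$.

\begin{proposition}\label{prop:escape}
Fix $m\geq0$.
\begin{enumerate}
\item\label{it:as} For every $x\in u(E)$ and $\nu_x$-almost every $\xi$, the set
$s_{x,\xi}^{-1}(T_m)$ is bounded.
\item\label{it:tozero} We have $q_m(x)\to0$ as the image of $x\in u(E)$ in
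$\pi\bs X$ leaves every compact set.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a $1$-separated and $1$-dense set $\Lambda\subset\fa^+$. It has polynomial
growth. The closed $1$-neighbourhood of $T_m$ lies in $T_{m'}$, where $m'=2m+1$.
It therefore suffices to show that
\[
  \Sigma(x)=\sum_{a\in\Lambda}\nu_x\{\xi\mid s_{x,\xi}(a)\in T_{m'}\}
\]
is finite and tends to zero. Indeed, \ref{it:as} then follows from the
Borel--Cantelli lemma, and \ref{it:tozero} follows from $q_m\leq\Sigma$.

Choose $\lambda>0$ such that the volume of a ball of radius $\varrho$ in $X$ is at
most a constant times $e^{\lambda\varrho}$. Put $\varepsilon=\delta/(\lambda m')$,
and fix $t\geq0$. For each $a\in\Lambda$, a point of $T_{m'}$ either has depth
greater than $t+\varepsilon|a|$, or it lies in
\[
  W_a=\{y\in X\mid d(y,\pi o)\leq m'(t+\varepsilon|a|+1)\}.
\]
The volume of $\pi\bs W_a^+$ is at most $c(t)e^{\delta|a|}$, where $c(t)$ does not
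depend on $a$. By Lemma~\ref{lem:decay},
\[
  \|M_a\one_{W_a^+}\|_{L^2(\pi\bs X)}\leq c_0\,c(t)^{1/2}e^{-\delta|a|/2}.
\]
Hence $F_t=\sum_{a\in\Lambda}M_a\one_{W_a^+}$ belongs to $L^2(\pi\bs X)$.
Lemma~\ref{lem:cusp} and \eqref{eq:local} give
\[
  \Sigma(x)\leq c_2e^{-\delta t}\sum_{a\in\Lambda}e^{-\delta\varepsilon|a|}
  +c_1\int_{B(x,1)}F_t\,d\vol .
\]
Both terms are finite. By Lemma~\ref{lem:model}\ref{it:mult}, the second is at
most a constant times the $L^2$-norm of $F_t$ on the image of $B(x,1)$ in
$\pi\bs X$. For fixed $t$ this tends to zero as $x$ goes to infinity in
$\pi\bs X$. The first term does not depend on $x$ and tends to zero as
$t\to\infty$.
\end{proof}

\section{General pushing construction}\label{sec:construction}

We continue to assume Setup~\ref{setup}. Let $E'$ be the $(r-1)$-skeleton of $E$.
The aim of this section is the following theorem.

\begin{theorem}\label{thm:push}
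There is a $\pi$-proper map $h\colon E'\times[0,\infty)\to Z$ with $h(e,0)=u(e)$
for all $e\in E'$.
\end{theorem}

The map $h$ will move each point along a geodesic ray. The endpoints of these rays
are chosen simplex by simplex, inside finite subcomplexes of the building which
we construct first.

\subsection{Carriers in the building}

\begin{lemma}\label{lem:connected}
A finite union $\Delta$ of apartments of $\partial X$ which share a chamber is
$(r-2)$-connected.
\end{lemma}

\begin{proof}
This is the argument of the Solomon--Tits theorem. The Tits metric is
$\mathrm{CAT}(1)$, and apartments are convex round spheres of dimension $r-1$.
Let $z$ be an interior point of the common chamber. Its antipode in each of the
apartments is an interior point of a chamber. Every other point of $\Delta$ is
joined to $z$ by a unique geodesic, which lies in $\Delta$ and depends
continuously on the point. Thus the inclusion of the $(r-2)$-skeleton into
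$\Delta$ is null-homotopic, and cellular approximation finishes the proof.
\end{proof}

Choose a point $x_\sigma\in u(\sigma)$ for every simplex $\sigma$ of $E'$,
equivariantly under $\pi$. Suppose that we are also given an equivariant family of
chambers $\xi_\sigma\in\cF$. We define finite sets $\cC(\sigma)\subset\cF$ by
induction on the dimension:
\begin{itemize}
\item For a vertex $\sigma$, let $\cC(\sigma)=\{\xi_\sigma\}$.
\item Otherwise, consider all $\eta\in\cC(\tau)$, where $\tau$ is a proper face of
$\sigma$. We require each such $\eta$ to be opposite to $\xi_\sigma$, so that the
two chambers lie in a unique apartment. Let $\cC(\sigma)$ consist of all chambers
of all these apartments.
\end{itemize}
If the opposition requirements hold for $\sigma$ and all of its faces, we say that
$\cC(\sigma)$ is \emph{defined}. In that case $\cC(\tau)\subset\cC(\sigma)$ for
every face $\tau$.

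\begin{lemma}\label{lem:choice}
There are an equivariant family of chambers $\xi_\sigma$ and integers
$m(\sigma)\geq-1$, depending only on the $\pi$-orbit of $\sigma$, such that:
\begin{enumerate}
\item\label{it:infty} For each $m$, only finitely many orbits have
$m(\sigma)<m$.
\item\label{it:defined} Every $\cC(\sigma)$ is defined.
\item\label{it:avoid} For $\eta\in\cC(\sigma)$, the sector $s_{x_\sigma,\eta}$
does not meet $T_{m(\sigma)}$.
\item\label{it:proper} For $\eta\in\cC(\sigma)$ and every $m$, the set
$s_{x_\sigma,\eta}^{-1}(T_m)$ is bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
For one simplex $\sigma$ in each orbit, choose $\xi_\sigma$ at random with law
$\nu_{x_\sigma}$. Make these choices independently and extend them equivariantly.
Then every $\xi_\sigma$ has law $\nu_{x_\sigma}$.

We claim that $\cC(\sigma)$ is almost surely defined, and that there is a
constant $c_3$, independent of $\sigma$, such that
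\begin{equation}\label{eq:law}
  \mathbb P\bigl(\cC(\sigma)\cap B\neq\emptyset\bigr)\leq c_3\,\nu_{x_\sigma}(B)
  \qquad\text{for every Borel set }B\subset\cF .
\end{equation}
The opposite pairs form an open subset of $\cF\times\cF$ which has full measure
for $\nu_x\otimes\nu_x$. For an element $w$ of the Weyl group and an opposite pair
$(\eta,\xi)$, let $\alpha_w(\eta,\xi)$ be the chamber of their apartment which has
Weyl distance $w$ from $\xi$. The map $\alpha_w$ is continuous and
$G$-equivariant. Hence $(\alpha_w)_*(\nu_x\otimes\nu_x)$ is a probability measure
invariant under the stabilizer of $x$, and so
\[
  (\alpha_w)_*(\nu_x\otimes\nu_x)=\nu_x .
\]

Now let $\tau$ be a proper face of $\sigma$. Let $\eta$ be one of the random
chambers listed in $\cC(\tau)$, and suppose by induction that its law is at most
$c\,\nu_{x_\tau}$. It depends only on the choices made for simplices of dimension
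less than $\dim\sigma$, so it is independent of $\xi_\sigma$. By
\eqref{eq:compare}, the law of $(\eta,\xi_\sigma)$ is at most
$ce^{\kappa D}\nu_{x_\sigma}\otimes\nu_{x_\sigma}$. The pair is therefore almost
surely opposite, and the law of $\alpha_w(\eta,\xi_\sigma)$ is at most
$ce^{\kappa D}\nu_{x_\sigma}$. The induction has at most $r-1$ steps, and the
number of chambers listed is bounded in terms of $G$. This proves the claim.

The set $\cC(\sigma)$ depends only on the choices made for the orbits of the faces
of $\sigma$. By Lemma~\ref{lem:model}\ref{it:bounded}, there is an $N$ such that
each orbit of simplices shares one of these choices with at most $N$ other orbits.
Put
\[
  p=\frac{1}{2\mathrm{e}\,c_3(N+1)},
\]
where $\mathrm e$ is Euler's number. We may assume $c_3\geq1$, so that $p<1$. Let
$m(\sigma)$ be the largest $m\geq-1$ with $q_m(x_\sigma)\leq p$. It exists because
$q_{-1}=0$ and $q_m(x_\sigma)=1$ for large $m$. Since $u$ is $\pi$-proper,
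Proposition~\ref{prop:escape}\ref{it:tozero} gives~\ref{it:infty}.

For each orbit, consider the event that \ref{it:defined}, \ref{it:avoid} and
\ref{it:proper} hold for its simplices. By \eqref{eq:law} and
Proposition~\ref{prop:escape}\ref{it:as}, it has probability at least $1-c_3p$.
It is given by a Borel subset of a finite product of copies of $\cF$. By inner
regularity, we may shrink it to a compact subset of that product which has
probability at least $1-2c_3p$.

The Lov\'asz local lemma \cite[Corollary~5.1.2]{AlonSpencer} says that finitely
many events can occur together if each fails with probability at most
$1/(\mathrm e(N+1))$ and is mutually independent of all but at most $N$ of the
others. Thus any finitely many of our compact events have a common point. The
space of all choices is a product of copies of $\cF$ and hence compact. So all of
the events have a common point.
\end{proof}

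\subsection{Extending over the skeleton}

\begin{proof}[Proof of Theorem~\ref{thm:push}]
Fix a family as in Lemma~\ref{lem:choice}. Let $\Delta_\sigma\subset\partial X$ be
the union of the closed chambers in $\cC(\sigma)$. We construct an equivariant map
$\beta\colon E'\to\partial X$ with $\beta(\sigma)\subset\Delta_\sigma$, treating
one simplex in each orbit and proceeding by dimension.

Send a vertex $\sigma$ to any point of $\xi_\sigma$. Suppose that
$1\leq\dim\sigma\leq r-1$ and that $\beta$ is defined on $\partial\sigma$. Then
$\beta(\partial\sigma)\subset\Delta_\sigma$, and $\Delta_\sigma$ is a finite union
of apartments containing $\xi_\sigma$. By Lemma~\ref{lem:connected}, $\beta$
extends to a map $\sigma\to\Delta_\sigma$. The resulting map $\beta$ is continuous
for the Tits topology, and hence also for the cone topology on $\partial X$.

Let $h(e,t)$ be the point at distance $t$ from $u(e)$ on the ray to $\beta(e)$.
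This defines a continuous equivariant map with $h(e,0)=u(e)$.

To see that $h$ is $\pi$-proper, let $C\subset\pi\bs Z$ be compact, and choose $m$
as in Lemma~\ref{lem:model}\ref{it:compact}. Suppose that $e\in\sigma$ and that
$h(e,t)$ lies over $C$. The point $\beta(e)$ belongs to some closed chamber
$\eta\in\cC(\sigma)$. The rays from $u(e)$ and from $x_\sigma$ to $\beta(e)$ stay
within distance $D$ of each other. Hence
\[
  s_{x_\sigma,\eta}(a)\in T_m\qquad\text{for some }a\in\fa^+\text{ with }|a|=t.
\]
By Lemma~\ref{lem:choice}\ref{it:avoid} this forces $m(\sigma)<m$, which leaves
only finitely many orbits of simplices $\sigma$. For each of them, $t$ is bounded
by Lemma~\ref{lem:choice}\ref{it:proper}. Thus the preimage of $C$ is compact
modulo $\pi$.
\end{proof}

A $\Z\pi$-module $V$ defines a local system on the quotient of every free
$\pi$-space, compatibly with equivariant maps. We write $\HH^*_c$ for cohomology
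with compact supports and $\HH^{\lf}_*$ for locally finite homology. Both are
invariant under proper homotopies.

\begin{corollary}\label{cor:push}
In Setup~\ref{setup}, for every $\Z\pi$-module $V$ and all $k<r$,
\[
  \HH^k_c(\pi\bs Z;V)=0\qquad\text{and}\qquad\HH^{\lf}_k(\pi\bs Z;V)=0 .
\]
\end{corollary}

\begin{proof}
Consider the composition
\[
  \HH^k_c(\pi\bs Z;V)\xrightarrow{\;u^*\;}\HH^k_c(\pi\bs E;V)
  \longrightarrow\HH^k_c(\pi\bs E';V).
\]
The first map is injective by Lemma~\ref{lem:model}\ref{it:dominate}. The second
is injective because $k\leq r-1$. By Theorem~\ref{thm:push}, the composition
factors through $\HH^k_c((\pi\bs E')\times[0,\infty);V)$, which is zero.

In the same way, $\HH^{\lf}_k(\pi\bs E';V)\to\HH^{\lf}_k(\pi\bs Z;V)$ is
surjective and factors through $\HH^{\lf}_k((\pi\bs E')\times[0,\infty);V)=0$.
\end{proof}

\section{Applying the general construction}\label{sec:applications}

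We now derive the results stated in the introduction. We write $\Ind_\pi^\Gamma V$
for $\Z\Gamma\otimes_{\Z\pi}V$.

\subsection{Vanishing of the Thom classes}\label{sec:vanishing}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
Assume first that $G$ has trivial centre and that $\Gamma$ is as in case (L) of
Setup~\ref{setup}. The cellular chain complex of $Z$ is a finite free resolution
of $\Z$ over $\Z\Gamma$. A $\Gamma$-equivariant cochain with values in
$\Ind_\pi^\Gamma V$ is determined by its component in the summand $V$. This
component is an arbitrary $\pi$-equivariant $V$-valued cochain supported on
finitely many $\pi$-orbits of cells. Therefore
\begin{equation}\label{eq:shapiro}
  \HH^k(\Gamma;\Ind_\pi^\Gamma V)\cong\HH^k_c(\pi\bs Z;V),
\end{equation}
and this vanishes for $k<r$ by Corollary~\ref{cor:push}.

Next let $\Gamma$ be any irreducible lattice in a group with trivial centre. By
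Selberg's lemma and Margulis' arithmeticity theorem~\cite{Margulis}, it has a
normal subgroup $\Gamma_0$ of finite index which is as in case (L). As a
$\Gamma_0$-module, $\Ind_\pi^\Gamma V$ is a finite direct sum of modules induced
from subgroups of infinite index. So $\HH^q(\Gamma_0;\Ind_\pi^\Gamma V)=0$ for
$q<r$. The Hochschild--Serre spectral sequence gives the claim for $\Gamma$.

In general, let $C$ be the intersection of $\Gamma$ with the finite centre of $G$.
Induction is transitive and $\pi C$ has infinite index, so we may assume
$C\subset\pi$. The cohomology of $C$ commutes with direct sums, whence
\[
  \HH^q(C;\Ind_\pi^\Gamma V)\cong\Ind_{\pi/C}^{\Gamma/C}\HH^q(C;V).
\]
By the previous case, $\HH^p(\Gamma/C;-)$ vanishes on these modules for $p<r$.
The Hochschild--Serre spectral sequence again gives the claim.
\end{proof}

\begin{remark}
In case (L), the space $Z$ is a cocompact model for $\mathrm E\Gamma$. A
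$\pi$-invariant subset of it is $\Gamma$-locally $\pi$-precompact exactly when its
image in $\pi\bs Z$ is relatively compact. So \eqref{eq:NSZ} is the group
\eqref{eq:shapiro} with $V=\Z$. Consequently, if $\pi$ has infinite index and
$k<r$, then all transfers $\HH_*(\Gamma)\to\HH_{*-k}(\pi)$ constructed in
\cite[Section~4]{NSZ} for ordinary homology are zero.
\end{remark}

\subsection{Fixed points}\label{sec:fixed}

Let $\Gamma<G$ be an irreducible lattice, let $R\neq0$ be a commutative ring, and
let $F_*$ be a free resolution of $\Z$ over $\Z\Gamma$. The following proposition
carries out the removal of Thom classes described in the introduction.

\begin{proposition}\label{prop:chain}
Let $\Gamma$ act by cellular automorphisms on a CW-complex $Y$ with $\dim Y<r$.
Suppose that there is a $\Gamma$-equivariant chain map
$\varphi\colon F_*\to C_*(Y;R)$ which is compatible with the augmentations. Then
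some vertex of $Y$ has a finite orbit.
\end{proposition}

\begin{proof}
Suppose not. The smallest subcomplex containing a cell has a finite non-empty set
of vertices. Hence all cell stabilizers have infinite index. The module
$C_k=C_k(Y;R)$ is thus a direct sum of modules induced from subgroups of infinite
index.

The group $\Gamma$ is of type $\mathrm{FP}_\infty$: modulo a finite normal
subgroup it has a subgroup of finite index with a finite classifying space, as in
the preceding proof. Its cohomology therefore commutes with direct sums, and
Theorem~\ref{thm:vanishing} gives
\[
  \HH^k(\Gamma;C_k)=0\qquad\text{for all }k<r.
\]

Assume that $\varphi_j=0$ for $j>k$, where $1\leq k<r$. This holds for $k=r-1$.
Then $\varphi_k\partial=\partial\varphi_{k+1}=0$, so $\varphi_k$ is a cocycle with
values in $C_k$. Hence $\varphi_k=b\,\partial$ for an equivariant map
$b\colon F_{k-1}\to C_k$. Replace $\varphi_k$ by zero and $\varphi_{k-1}$ by
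$\varphi_{k-1}-\partial b$. The result is again a chain map compatible with the
augmentations, and it vanishes in degrees greater than $k-1$.

By descending induction we may assume that $\varphi_j=0$ for all $j>0$. Then
$\varphi_0$ factors through $F_0/\partial F_1=\Z$. The image of $1\in\Z$ is an
invariant $0$-chain with augmentation $1\in R$. Its support is a finite non-empty
invariant set of vertices, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Since $Y$ is $R$-acyclic, $C_*(Y;R)$ is a resolution of $R$. The map $\Z\to R$
therefore lifts to an equivariant chain map $F_*\to C_*(Y;R)$, and
Proposition~\ref{prop:chain} applies. A complete $\mathrm{CAT}(0)$ complex is
contractible, and the circumcentre of a finite orbit in it is a fixed point
\cite[II.2.8]{BridsonHaefliger}. This gives $\FA_{r-1}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cover}]
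Take the components of the preimages in $X$ of the given open sets. They form a
$\Gamma$-invariant open cover whose nerve $Y$ has dimension less than $r$. A
locally finite partition of unity on $\Gamma\bs X$ gives an equivariant map
$X\to Y$. Since $X$ is a free contractible $\Gamma$-complex, cellular
approximation yields a chain map as in Proposition~\ref{prop:chain}. So some
vertex of $Y$ has a stabilizer of finite index. Up to conjugation, this stabilizer
is the image of the fundamental group of the corresponding open set.
\end{proof}

\begin{example}
Acyclicity in the top dimension is needed in Theorem~\ref{thm:fixed}. The group
$\SL_n(\Z)$ acts on the Tits building of $\SL_n(\Q)$. This complex has dimension
$n-2=r-1$ and is $(n-3)$-connected, but no vertex has a finite orbit.
\end{example}

\subsection{Cohomological dimension}\label{sec:dimension}

\begin{proof}[Proof of Theorem~\ref{thm:dimension}]
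As $\pi$ is torsion-free, it embeds in the quotient of $G$ by its centre. So we
are in case (U) of Setup~\ref{setup}. The manifold $\pi\bs X$ is aspherical, and
it is orientable because $G$ is connected. For every $\Z\pi$-module $V$,
Poincar\'e duality gives
\[
  \HH^j(\pi;V)\cong\HH^{\lf}_{\dim X-j}(\pi\bs X;V).
\]
By Corollary~\ref{cor:push}, this group vanishes for $j>\dim X-r$. The last
assertion holds because a cover of infinite degree of a closed manifold has
infinite volume and positive injectivity radius.
\end{proof}

We finish with two examples which delimit Theorem~\ref{thm:dimension}.

\begin{example}\label{ex:sharp}
Let $G=\SL_n(\R)$ with $n\geq3$. Let $\pi$ be a torsion-free cocompact lattice in
the block diagonal subgroup $\SL_{n-1}(\R)\times\R_{>0}$. It acts cocompactly on a
totally geodesic submanifold $X'\subset X$ of dimension $n(n-1)/2$. The nearest
point projection to $X'$ is equivariant and $1$-Lipschitz. So the non-compact
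manifold $\pi\bs X$ has positive injectivity radius, and hence infinite volume.
We have
\[
  \cd\pi=\frac{n(n-1)}{2}=\dim X-(n-1)=\dim X-r .
\]
\end{example}

\begin{example}\label{ex:cusp}
Let $\Gamma$ be a torsion-free lattice of $\Q$-rank one in a simple group of real
rank $r\geq2$. A boundary component of $\Gamma\bs Z$ is a closed aspherical
manifold of dimension $\dim X-1$. Its fundamental group $\pi$ is a subgroup of
infinite index in $\Gamma$, and $\cd\pi=\dim X-1>\dim X-r$. Thus the hypothesis on
the injectivity radius is necessary. There is no conflict with
Theorem~\ref{thm:vanishing}, since Poincar\'e duality for $\pi\bs Z$ involves the
boundary.
\end{example}

\begin{thebibliography}{99}\small

\bibitem{AlonSpencer} N.~Alon and J.~H. Spencer, \emph{The probabilistic method},
4th ed., Wiley, 2016.

\bibitem{BaderSauer} U.~Bader and R.~Sauer, \emph{Higher Kazhdan property and
unitary cohomology of arithmetic groups}, arXiv:2308.06517.

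\bibitem{BaderSauerSurvey} U.~Bader and R.~Sauer, \emph{Higher property T and
below-rank phenomena of lattices}, preprint, 2025.

\bibitem{BorelSerre} A.~Borel and J.-P. Serre, \emph{Corners and arithmetic
groups}, Comment. Math. Helv. \textbf{48} (1973), 436--491.

\bibitem{BridsonHaefliger} M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of
non-positive curvature}, Springer, 1999.

\bibitem{CMW} C.~Connell, D.~B. McReynolds and S.~Wang, \emph{Homological
dimension of discrete subgroups in simple Lie groups}, preprint, 2025.

\bibitem{Cowling} M.~Cowling, \emph{Sur les coefficients des repr\'esentations
unitaires des groupes de Lie simples}, Lecture Notes in Math. \textbf{739},
Springer, 1979, 132--178.

\bibitem{CHH} M.~Cowling, U.~Haagerup and R.~Howe, \emph{Almost $L^2$ matrix
coefficients}, J. Reine Angew. Math. \textbf{387} (1988), 97--110.

\bibitem{Engel} A.~Engel, \emph{Wrong way maps in uniformly finite homology and
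homology of groups}, J. Homotopy Relat. Struct. \textbf{13} (2018), 423--441.

\bibitem{Farb} B.~Farb, \emph{Group actions and Helly's theorem}, Adv. Math.
\textbf{222} (2009), 1574--1588.

\bibitem{FraczykLowe} M.~Fr\k{a}czyk and B.~Lowe, \emph{Minimal submanifolds and
waists of locally symmetric spaces}, arXiv:2412.01510.

\bibitem{KleinbockMargulis} D.~Y. Kleinbock and G.~A. Margulis, \emph{Logarithm
laws for flows on homogeneous spaces}, Invent. Math. \textbf{138} (1999),
451--494.

\bibitem{Leuzinger} E.~Leuzinger, \emph{Tits geometry, arithmetic groups, and the
proof of a conjecture of Siegel}, J. Lie Theory \textbf{14} (2004), 317--338.

\bibitem{LeuzingerYoung} E.~Leuzinger and R.~Young, \emph{Filling functions of
arithmetic groups}, Ann. of Math. \textbf{193} (2021), 733--792.

\bibitem{Margulis} G.~A. Margulis, \emph{Discrete subgroups of semisimple Lie
groups}, Springer, 1991.

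\bibitem{Monod} N.~Monod, \emph{On the bounded cohomology of semi-simple groups,
$S$-arithmetic groups and products}, J. Reine Angew. Math. \textbf{640} (2010),
167--202.

\bibitem{NSZ} M.~Nitsche, T.~Schick and R.~Zeidler, \emph{Transfer maps in
generalized group homology via submanifolds}, Doc. Math. \textbf{26} (2021),
947--979.

\bibitem{Oh} H.~Oh, \emph{Uniform pointwise bounds for matrix coefficients of
unitary representations and applications to Kazhdan constants}, Duke Math. J.
\textbf{113} (2002), 133--192.

\bibitem{Watatani} Y.~Watatani, \emph{Property T of Kazhdan implies property FA of
Serre}, Math. Japon. \textbf{27} (1982), 97--103.

\end{thebibliography}

\end{document}
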